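\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\GIET}{\mathrm{GIET}}
\newcommand{\FUC}{(\mathrm{F}_{\mathrm{UC}})}

\title{A finitely presented simple group of circle homeomorphisms with fixed points on all uniformly convex Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an infinite, finitely presented, simple group of homeomorphisms of the circle which has a fixed point whenever it acts isometrically on a uniformly convex Banach space. Its lift to the line is a finitely presented left-orderable group with the same property. Moreover, every countable group of circle homeomorphisms is contained in a finitely generated one with this fixed point property. It follows that a countable group of generalized interval exchange transformations lies in a group of such transformations with the fixed point property if and only if its elements have a uniformly bounded number of discontinuities.
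\end{abstract}

\section{Introduction}

Let $\GIET$ be the group of generalized interval exchange transformations, that is, of piecewise continuous bijections of $[0,1]$ considered up to finite sets. A basic problem is to decide which groups embed in $\GIET$ and in its natural subgroups, and the main tool is to count discontinuities. In this way Novak \cite{Nov} proved that the group of interval exchanges has no distorted element of infinite order, and Dahmani, Fujiwara and Guirardel \cite{DFG} proved that it has no infinite subgroup with Kazhdan's property (T). Cornulier \cite{Cor} extended the second result to piecewise projective maps. For the whole of $\GIET$, Guelman and Militon \cite{GM} showed that this count is the only obstruction to distortion. An element is distorted exactly when its powers have a bounded number of discontinuities, or equivalently when it is conjugate to a homeomorphism of a finite union of circles.

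The corresponding problem for rigid groups also reduces to the circle, where it is a central question. Lattices in simple Lie groups of higher rank with finite center act on the circle with finite image \cite{Wit,Ghy,DH}. They also have a fixed point in every isometric action on a uniformly convex Banach space \cite{Opp,LS}, and one may hope that the second fact explains the first. For diffeomorphisms it does. Navas \cite{Nav02} proved that a Kazhdan group of $C^{1+\alpha}$ diffeomorphisms of the circle is finite if $\alpha>1/2$, and the fixed point property on all $L^p$ spaces, $1<p<\infty$, gives the same conclusion for every $\alpha>0$ (see \cite{BFGM}). For homeomorphisms, the question is asked in \cite[Questions 2 and 3]{Nav18}, already in the case of Hilbert spaces.

The closest earlier examples are the action of $\mathrm{SL}_2(\Z)\ltimes\Z^2$ on a blown-up circle \cite{Nav18}, which only gives relative property (T), and an uncountable topological group with property (T) found by Duchesne \cite{Duc}. Allowing countably many singular points does not help \cite{LMT}. Among relatives of Thompson's groups, the higher Brin--Thompson groups were recently shown to have property (T) \cite{FSS}, but they act on products of Cantor sets.

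In this article, we show that the fixed point property on all uniformly convex spaces is no obstruction to acting on the circle, even for a finitely presented simple group (Theorem \ref{thm:main}). In fact it puts no restriction on the countable groups of circle homeomorphisms which occur as subgroups (Theorem \ref{thm:embedding}). This gives a version for groups of the theorem of Guelman and Militon (Theorem \ref{thm:giet}).

Our group is obtained by adding a few self-similar homeomorphisms to Thompson's group $T$. The proof of the fixed point property has three ingredients. First, in a Heisenberg group, a bound on the displacement of a sparse set of powers of the two generators forces a bound on the displacement of a much larger set of central elements. The averaging estimate behind this is due to Oppenheim \cite{Opp} (see also \cite{LS}), and what we add is the sparse choice of exponents. Second, these central elements serve to retrieve many elements of $T$ stored in a single homeomorphism. This device was used to produce distortion in \cite{CF,Avi,GM}. Third, a circumcenter argument turns a point fixed by $T$ into a point fixed by the whole group. Feeding a gain in size back into a construction is also the principle behind the super-expanders of Mendel and Naor \cite{MN}.

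\section{Statement of the results}

Groups are discrete, Banach spaces are real, and actions on Banach spaces are by affine isometries. We write $\Sone=\R/\Z$.

\begin{definition}
A group has property $\FUC$ if each of its actions on a uniformly convex Banach space has a fixed point.
\end{definition}

For countable groups, the case of Hilbert spaces is property (T) \cite[Theorem 2.12.4]{BHV}. Property $\FUC$ is much stronger: it covers all $L^p$ spaces with $1<p<\infty$.

\begin{theorem}\label{thm:main}
There exists a finitely presented simple subgroup $G$ of $\Homeo_+(\Sone)$ which contains Thompson's group $T$ and has property $\FUC$.
\end{theorem}

The group $G$ is explicit. Like every countable group of circle homeomorphisms, it is conjugate to a group of bi-Lipschitz maps \cite{DKN}. So the results on diffeomorphisms recalled above fail in the Lipschitz category.

\begin{theorem}\label{thm:embedding}
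Every countable subgroup of $\Homeo_+(\Sone)$ is contained in a finitely generated simple subgroup of $\Homeo_+(\Sone)$ with property $\FUC$. Every countable subgroup of $\Homeo(\Sone)$ is contained in a finitely generated subgroup of $\Homeo(\Sone)$ with property $\FUC$.
\end{theorem}

\begin{corollary}\label{cor:line}
There exists a nontrivial finitely presented left-orderable group with property $\FUC$. Every countable left-orderable group embeds in a finitely generated left-orderable group with property $\FUC$.
\end{corollary}

For $f\in\GIET$, let $d(f)$ be the number of points of $(0,1)$ where the two one-sided limits of $f$ differ. Let $\Sone_n$ be the disjoint union of $n$ circles. A homeomorphism between complements of finite subsets of $[0,1]$ and of $\Sone_n$ conjugates $\Homeo(\Sone_n)$ to a subgroup of $\GIET$, which we call a \emph{group of multihomeomorphisms}.

\begin{theorem}\label{thm:giet}
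Let $H$ be a countable subgroup of $\GIET$. The following are equivalent.
\begin{enumerate}
\item $H$ is contained in a finitely generated subgroup of $\GIET$ with property $\FUC$.
\item $H$ is contained in a subgroup of $\GIET$ with property (T).
\item The function $d$ is bounded on $H$.
\item $H$ is contained in a group of multihomeomorphisms.
\end{enumerate}
\end{theorem}

By \cite{GM}, when $H$ is cyclic these conditions hold exactly when its generator is distorted in $\GIET$.

Section \ref{s:prelim} contains preliminaries. In Section \ref{s:construction} we construct $G$ and prove that it is finitely presented and simple. Section \ref{s:fixed} proves property $\FUC$, and Section \ref{s:embedding} proves the other three statements.

\section{Preliminaries on Thompson's groups and on uniformly convex spaces}\label{s:prelim}

We write $[g,h]=ghg^{-1}h^{-1}$. A \emph{standard interval} is an interval $[k2^{-j},(k+1)2^{-j}]$ with $j\geq1$ and $0\leq k<2^j$, seen in $[0,1]$ or in $\Sone$. Its \emph{address} is the binary word of length $j$ which represents $k$. Standard intervals are closed, so that disjoint ones do not touch. For $g\in\Homeo_+([0,1])$ and a standard interval $I$, we denote by $g_I$ the homeomorphism which is the identity outside $I$ and which, on $I$, is the conjugate of $g$ by the increasing affine map $[0,1]\to I$.

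Thompson's groups $F\subset\Homeo_+([0,1])$ and $T\subset\Homeo_+(\Sone)$ consist of the piecewise affine homeomorphisms which preserve the dyadic rationals, with finitely many breakpoints, all dyadic, and with slopes in $2^{\Z}$. We use the following facts from \cite{CFP}.
\begin{enumerate}
\item[(T1)] The groups $F$ and $T$ are finitely presented and $T$ is simple. The commutator subgroup $F'$ consists of the elements of $F$ which are trivial near $0$ and $1$. The pointwise stabilizer $T_A$ of a standard interval $A$ is isomorphic to $F$.
\item[(T2)] An element of $T$ maps every sufficiently short standard interval affinely onto a standard interval.
\item[(T3)] Given two lists of $k$ pairwise disjoint standard intervals in the same cyclic order, some element of $T$ maps the first list affinely onto the second. Also, any proper closed arc can be mapped by $T$ into the interior of any standard interval.
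\end{enumerate}
We also use that every element of $F'$ is a product of two commutators of elements of $F'$ \cite[Theorem 1.1]{GG}. Note that $tg_It^{-1}=g_{t(I)}$ when $t\in T$ maps $I$ affinely onto a standard interval.

We fix a finite symmetric generating set $S_T$ of $T$, a standard interval $I_0$, and an element $\tau\in F$ equal to $x\mapsto x/2$ on $[0,1/2]$. We put $J_0=[3/8,1/2]$. For $r\geq0$, the map $\tau^r$ is affine on $J_0$, and the intervals $\tau^r(J_0)$ are standard and pairwise disjoint.

\begin{lemma}\label{lem:frag}
For every standard interval $I$ there is a finite set $\Sigma\subset T$ such that every element of $T$ is a product of four elements $sf_Is^{-1}$ with $s\in\Sigma$ and $f\in F'$.
\end{lemma}

\begin{proof}
Fix disjoint standard intervals $A$ and $B$. By (T3), each of $T_A$ and $T_B$ is conjugate in $T$ to a subgroup of $\{f_I\mid f\in F'\}$. So it suffices to prove that $T=T_AT_BT_AT_B$.

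Let $t\in T$. Choose a standard interval $A'$ disjoint from $B$, so short that $t$ maps it affinely onto a standard interval which misses $A$ or misses $B$. By (T3), there are $s_1\in T_B$ mapping $A$ affinely onto $A'$, then $s_2\in T_A$ mapping $t(A')$ affinely onto a standard interval disjoint from $B$, and then $s_3\in T_B$ mapping this interval affinely onto $A$. Hence $s_3s_2ts_1\in T_A$.
\end{proof}

A Banach space $E$ is uniformly convex if for every $\varepsilon>0$ there is $\delta(\varepsilon)>0$ such that $\|\xi+\eta\|/2\leq1-\delta(\varepsilon)$ for all vectors of the unit ball with $\|\xi-\eta\|\geq\varepsilon$. A nonempty bounded subset of such a space is contained in a unique closed ball of minimal radius, whose center is its \emph{circumcenter}. So an action with a bounded orbit has a fixed point. It follows that $\FUC$ passes from a subgroup of finite index to the whole group. It also passes to a direct product of two groups, since the second factor preserves the fixed subspace of the first.

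Given an action of a group $\Gamma$ on $E$ and $p\in E$, we put $|g|_p=\|gp-p\|$ and $|A|_p=\sup_{g\in A}|g|_p$ for $A\subset\Gamma$. We have $|gh|_p\leq|g|_p+|h|_p$ and $|g^{-1}|_p=|g|_p$.

Fix a nonprincipal ultrafilter $\omega$. Given points $p_n\in E$ and numbers $\mu_n>0$, the \emph{rescaled limit} $E_\omega$ is the ultraproduct of the copies of $E$ with origin $p_n$ and norm $\|\cdot\|/\mu_n$. It is uniformly convex. The group of sequences $(g_n)$ in $\Gamma$ such that $|g_n|_{p_n}/\mu_n$ is bounded acts on it. The following argument of Gromov is well known (see \cite{Sta}).

\begin{lemma}\label{lem:scaling}
Let $\Gamma$ be generated by a finite set $S$. If $\Gamma$ does not have property $\FUC$, then it has an action on a uniformly convex space with $\inf_p|S|_p>0$.
\end{lemma}

\begin{proof}
Take an action on a uniformly convex space $E$ without fixed point. For each $n$ there is a point $p_n$ such that $|S|_q\geq|S|_{p_n}/2$ whenever $\|q-p_n\|\leq n|S|_{p_n}$. Otherwise we could halve the displacement indefinitely along a Cauchy sequence, whose limit would be fixed. In the rescaled limit with $\mu_n=|S|_{p_n}$, every point $q$ satisfies $|S|_q\geq1/2$.
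\end{proof}

\section{Construction of the group}\label{s:construction}

We first define a group $\overline G$ and prove that it is finitely presented. We then find a simple subgroup $G$ of finite index in $\overline G$, and a Heisenberg subgroup of $G$.

\subsection{Self-similar homeomorphisms}

For $1\leq i\leq8$, let $c_i$ be the word $001^i01^{9-i}$ of length $12$, and let $[i]$ be the standard interval with address $c_i$. The intervals $[1],\dots,[8]$ are pairwise disjoint and lie in $(0,1)$ in this order. Each $c_i$ ends with $1$, and contains $00$ at its beginning and nowhere else. Hence
\begin{equation}\label{eq:overlap}
\text{no nonempty proper suffix of a word $c_i$ is a prefix of a word $c_j$.}
\end{equation}
For a standard interval $I$, we write $I[i]$ for the interval whose address is that of $I$ followed by $c_i$.

Define two automorphisms of $\Z^3$, of orders $2$ and $3$, by
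$$a(v_1,v_2,v_3)=(2v_2+2v_3-v_1,v_2,v_3),\qquad b(v_1,v_2,v_3)=(v_2,v_3,v_1).$$
For $v\in\Z^3$ and $f\in\Homeo_+([0,1])$, define homeomorphisms of $[0,1]$ by
\begin{align}
\psi(v)&=(\tau^{v_1})_{[1]}\;\psi(bav)_{[2]}\;\psi(b^2av)_{[3]}\;(\tau^{(av)_1})_{[4]},\label{eq:psi}\\
\zeta(v,f)&=\zeta(v,f)_{[5]}\;\psi(v)_{[6]}\;f_{[7]}\;\zeta(v,f)_{[8]}.\label{eq:zeta}
\end{align}
The meaning is the following. Repeated substitution prescribes a copy of $f$, of a power of $\tau$, or of the identity on each interval $[i_1]\cdots[i_k][j]$, where $k\geq0$, the indices $i_1,\dots,i_k$ belong to $\{2,3,5,6,8\}$ and $j\in\{1,4,7\}$. These intervals are pairwise disjoint, and we take the identity outside their union. Both $\psi$ and $\zeta$ are group homomorphisms, and their images commute because they have disjoint supports.

Let $\Lambda=\Z^3\times\Z^3\times F$ and $\theta(v,v',f)=\psi(v)\zeta(v',f)$. The two formulas combine into
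\begin{equation}\label{eq:theta}
\theta(h)=\prod_{i\in\{2,3,5,6,8\}}\theta(A_ih)_{[i]}\prod_{j\in\{1,4,7\}}\lambda_j(h)_{[j]}\qquad(h\in\Lambda),
\end{equation}
where the $A_i$ are endomorphisms of $\Lambda$ and the $\lambda_j$ are homomorphisms $\Lambda\to F$. We define $\overline G\subset\Homeo_+(\Sone)$ as the group generated by $T$ and all the $\theta(h)_I$.

\begin{lemma}\label{lem:infinite}
If $h\in\Lambda$ is nontrivial, the set of points moved by $\theta(h)$ has infinitely many connected components.
\end{lemma}

\begin{proof}
The first coordinates of $v$, $bav$ and $b^2av$ are $v_1$, $v_2$ and $v_3$. So $\psi(v)$ is nontrivial for $v\neq0$. It is then nontrivial on each of the pairwise disjoint intervals $[2]^k[3]$, where it is a copy of $\psi(b^2a(ba)^kv)$. Likewise $\zeta(v',f)$ is a copy of $\psi(v')$ on each $[5]^k[6]$ and a copy of $f$ on each $[5]^k[7]$.
\end{proof}

\subsection{Finite presentation}

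The next proof follows the pattern used by Scott \cite{Sco} for self-similar extensions of Thompson's group $V$.

\begin{proposition}\label{prop:fp}
The group $\overline G$ is finitely presented.
\end{proposition}

\begin{proof}
Choose $t_0\in T$ mapping $I_0$ affinely onto a standard interval disjoint from $I_0$. In the free product $T*\Lambda$, impose that $\Lambda$ commutes with $T_{I_0}$ and with $t_0\Lambda t_0^{-1}$. This takes finitely many relations. For $h\in\Lambda$ and a standard interval $I$, we can then define $h_I=tht^{-1}$, where $t\in T$ is any element mapping $I_0$ affinely onto $I$. By (T3), $h_I$ and $h'_J$ commute when $I$ and $J$ are disjoint. Next impose
\begin{equation}\label{eq:expand}
h_I=\prod_i(A_ih)_{I[i]}\prod_j\lambda_j(h)_{I[j]}
\end{equation}
for $I=I_0$ and $h$ in a finite generating set of $\Lambda$, where the second product is an element of $T$. Both sides are homomorphisms in $h$, so \eqref{eq:expand} holds for all $h$, and by conjugation for all $I$. We obtain a finitely presented group $\widehat G$. By \eqref{eq:theta}, the assignment $h_I\mapsto\theta(h)_I$ and the identity of $T$ define a surjection $\widehat G\to\overline G$. We prove that it is injective.

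Call \emph{block} a product of elements of $\widehat G$ of the form $h_I$ over pairwise disjoint intervals, and let $\Phi$ be the set of blocks. Applying \eqref{eq:expand} repeatedly to the factors of a block $\varphi$ gives $\varphi=s\varphi_1=\varphi_1s$, where $s\in T$ and $\varphi_1$ is a block. We call this an \emph{expansion}.

We have $\Phi T\subset T\Phi$. Indeed, given $t\in T$, expand $\varphi$ until $t^{-1}$ maps each interval of $\varphi_1$ affinely onto a standard interval. Then $t^{-1}\varphi_1t$ is a block and $\varphi t=st(t^{-1}\varphi_1t)$.

We also have $\Phi\Phi\subset T\Phi$. Let $\varphi$ and $\varphi'$ be blocks, and let $N$ exceed the lengths of the addresses of all their intervals. Expand both until every address has length in $[N,N+11]$. Every address now ends with some $c_i$. By \eqref{eq:overlap}, none is a proper prefix of another, so any two of the intervals are equal or have disjoint interiors. After expanding every factor once more, any two are equal or disjoint. Thus $\varphi\varphi'=s\varphi_1\varphi_1's'$, where $\varphi_1\varphi_1'$ is a block, and we conclude by the previous paragraph.

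Hence $T\Phi$ is a subgroup, and $\widehat G=T\Phi$. Suppose that $t\varphi$ acts trivially on the circle. Then $\varphi$ acts as an element of $T$, so the set of points it moves has finitely many components. By Lemma \ref{lem:infinite}, every factor of $\varphi$ is trivial. Then $t$ is trivial too.
\end{proof}

\subsection{A simple subgroup of finite index}

\begin{definition}
A homeomorphism $w\in\Homeo_+([0,1])$ is \emph{self-replicating} if, for all $k\geq1$ and all pairwise disjoint standard intervals $I_1,\dots,I_k$, the product $w_{I_1}\cdots w_{I_k}$ is conjugate to $w_{I_0}$ by an element of $T$.
\end{definition}Deleting the last factor of \eqref{eq:zeta} gives a homomorphism
$$W(v,f)=\zeta(v,f)_{[5]}\;\psi(v)_{[6]}\;f_{[7]}.$$

\begin{lemma}\label{lem:W}
Let $v\in\Z^3$ and $f\in\Homeo_+([0,1])$.
\begin{enumerate}
\item $W(v,f)$ is self-replicating.
\item Let $g$ be one of $\zeta(v,f)$, $\psi(v)$ and $f$, and let $I$ and $J$ be disjoint standard intervals. Then $g_Ig_J^{-1}$ is the product of a conjugate of $W(v,f)_{I_0}$ and a conjugate of its inverse, by elements of $T$.
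\end{enumerate}
In both statements the conjugating elements can be chosen independently of $(v,f)$.
\end{lemma}

\begin{proof}
A product of $k$ disjoint copies of $W(v,f)$ consists of copies of $\zeta(v,f)$, $\psi(v)$, $f$, repeated $k$ times in this cyclic order on $3k$ pairwise disjoint standard intervals. Substituting \eqref{eq:zeta} into $W(v,f)_{I_0}$ a total of $k-1$ times gives a description of the same kind. So the first point follows from (T3).

By (T3), the element $\zeta(v,f)_{I_1}\psi(v)_{I_2}f_{I_3}$ is conjugate to $W(v,f)_{I_0}$ for any disjoint $I_1,I_2,I_3$ in cyclic order. For the second point, take the quotient of two such elements in which the interval carrying $g$ is respectively $I$ and $J$. The other two intervals are the same for both and lie in one component of $\Sone\setminus(I\cup J)$.
\end{proof}

\begin{lemma}\label{lem:simple}
A subgroup $\Gamma$ of $\Homeo_+(\Sone)$ generated by $T$ and by elements $w_{I_0}$, with $w$ self-replicating, is simple.
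\end{lemma}

\begin{proof}
Let $N$ be a nontrivial normal subgroup. Choose $g\in N$ and a standard interval $I$ disjoint from $g(I)$. For $s,t\in T$ supported in $I$ we have $[s,t]=[[s,g],t]\in N$. So $N\cap T$ is nontrivial, and $T\subset N$. In $\Gamma/N$ all the copies $w_I$ are equal, and self-replication gives $w_I^2=w_I$. Hence $N=\Gamma$.
\end{proof}

We define $G$ as the group generated by $T$ and the elements $W(v,f)_{I_0}$ with $(v,f)\in\Z^3\times F$.

\begin{proposition}\label{prop:G}
The group $G$ is simple and finitely presented. It has finite index in $\overline G$ and contains the fourth power of every element of $\overline G$.
\end{proposition}

\begin{proof}
Simplicity follows from Lemmas \ref{lem:W} and \ref{lem:simple}. Let $\mathcal G=\psi(\Z^3)\cup\zeta(\Z^3\times F)$. Let $N$ be generated by $T$ and by the $g_Ig_J^{-1}$ with $g\in\mathcal G$ and $I,J$ disjoint. By Lemma \ref{lem:W}, $N\subset G$. Any two standard intervals are joined by a chain in which consecutive intervals are disjoint, so $N$ contains $g_Ig_J^{-1}$ for all $I$ and $J$.

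Let $\gamma$ be one of the generators of $N$ and $g\in\mathcal G$. There are standard intervals $J$ and $J'$ with $\gamma g_J\gamma^{-1}=g_{J'}$: use (T2) if $\gamma\in T$, and take $J=J'$ outside the support of $\gamma$ otherwise. Then
$$g_I\gamma g_I^{-1}=(g_Ig_J^{-1})(g_Jg_{J'}^{-1})\,\gamma\,(g_Jg_I^{-1})\in N.$$
Hence $N$ is normal in $\overline G$. In the quotient, the class $\bar g$ of $g_I$ does not depend on $I$. Since copies on disjoint intervals commute, the quotient is abelian. In additive notation, \eqref{eq:zeta} and \eqref{eq:psi} give
$$\overline{\zeta(v,f)}=-\overline{\psi(v)},\qquad \overline{\psi\big((ba+b^2a-1)v\big)}=0.$$
The matrix $ba+b^2a-1$ has rows $(-1,1,1)$, $(-1,1,3)$, $(-1,3,1)$ and determinant $4$. So the order of $\overline G/N$ divides $4$. Finite presentability now follows from Proposition \ref{prop:fp}.
\end{proof}

\subsection{A Heisenberg subgroup}

The construction below is a variant of the blow-up action recalled in the introduction.

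\begin{proposition}\label{prop:heis}
There exist $x\in T$, elements $y,z,e\in G$ and a standard interval $K$ with the following properties.
\begin{enumerate}
\item $z=[x,y]$, and $z$ commutes with $x$ and $y$.
\item $y^k=x^ke\,x^{-2k}e^{-1}x^k$ for all $k\in\Z$.
\item $z$ coincides with $(\tau^{64})_K$ on $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take disjoint standard intervals $I_1,I_2,I_3$ in cyclic order, and define a homomorphism $\Theta\colon\Z^3\to\overline G$ by
$$\Theta(v)=\psi(v)_{I_1}\,\psi(bv)_{I_2}\,\psi(b^2v)_{I_3}.$$
Replacing $v$ by $bv$ permutes the three factors cyclically. By (T3), some $t_b\in T$ satisfies $t_b\Theta(v)t_b^{-1}=\Theta(bv)$ for all $v$. Substituting \eqref{eq:psi} in the first factor shows that $\Theta(v)$ consists of copies of
$$\tau^{v_1},\quad\psi(bav),\quad\psi(b^2av),\quad\tau^{(av)_1},\quad\psi(bv),\quad\psi(b^2v)$$
on six disjoint standard intervals, in this cyclic order. Replacing $v$ by $av$ rotates this list by three places. So some $t_a\in T$ satisfies $t_a\Theta(v)t_a^{-1}=\Theta(av)$ for all $v$.

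Put $u=b^{-1}aba$ and $x=t_b^{-1}t_at_bt_a$, so that $x\Theta(v)x^{-1}=\Theta(uv)$. We have
$$u(v_1,v_2,v_3)=(-v_1+2v_2+2v_3,\;-2v_1+3v_2+6v_3,\;v_3).$$
Thus $u$ fixes $(1,1,0)$, sends $(-1,1,0)$ to $(-1,1,0)+4(1,1,0)$, and satisfies $u^k(0,0,1)=(4k^2-2k,4k^2+2k,1)$ for all $k\in\Z$. Take
$$e=\Theta(0,0,4),\qquad y=\Theta(-16,16,0),\qquad z=\Theta(64,64,0),\qquad K=I_1[1].$$
These three elements are fourth powers, so they belong to $G$. The three properties follow from the formulas.
\end{proof}

\section{The group has the fixed point property}\label{s:fixed}

In Paragraph \ref{ss:central} we show how a point fixed by $T$ gives a point fixed by a larger group. Paragraphs \ref{ss:heis} and \ref{ss:storing} provide the estimates which bound the displacement of large finite subsets of $T$. We combine them in Paragraph \ref{ss:end}.

\subsection{A central lemma}\label{ss:central}

Let $\Gamma$ be any group containing $T$. A \emph{cell} of $\Gamma$ is a family $w=(w_I)$ of elements of $\Gamma$, indexed by the standard intervals, such that $tw_It^{-1}=w_J$ whenever $t\in T$ maps $I$ affinely onto $J$. Given a set $\mathcal C$ of cells, a \emph{$\mathcal C$-product} is a product $w^1_{I_1}\cdots w^k_{I_k}$ with $k\geq0$, where the $w^i$ belong to $\mathcal C$ and the $I_i$ are pairwise disjoint.

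\begin{lemma}\label{lem:central}
Let $\Gamma$ act on a uniformly convex space. Suppose that $T$ fixes a point $p$ and that $|\gamma|_p$ is bounded as $\gamma$ ranges over the $\mathcal C$-products. Then some point is fixed by $T$ and by all the $w_I$ with $w\in\mathcal C$.
\end{lemma}

\begin{proof}
For a standard interval $V$, let $O_V$ be the set of points $\gamma p$, where $\gamma$ is a $\mathcal C$-product whose intervals lie in $V$. Let $o_V$ be its circumcenter. If $t\in T$ maps $V$ affinely onto $V'$, then $tO_V=O_{V'}$, because $t$ fixes $p$. Hence $to_V=o_{V'}$, and all the sets $O_V$ have the same circumradius $\rho$.

By uniqueness of the circumcenter, any subset of $O_V$ with circumradius $\rho$ has circumcenter $o_V$. In particular $o_{V'}=o_V$ when $V'\subset V$, so $o_V$ depends only on the half circle which contains $V$. By (T3), two disjoint standard intervals in the same half can be mapped affinely to different halves. So $o_V$ is a point $o$ which does not depend on $V$. By (T2), it is fixed by $T$.

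Finally let $w\in\mathcal C$, and choose disjoint standard intervals $I$ and $V'$ in $V$. The set $w_IO_{V'}$ is contained in $O_V$. It has circumradius $\rho$ and circumcenter $w_Io$. Hence $w_Io=o$, and the same holds for every $I$ by conjugation.
\end{proof}

\begin{corollary}\label{cor:central}
Let $\Gamma\subset\Homeo_+(\Sone)$ be generated by $T$ and the elements $w_{I_0}$, where $w$ ranges over a finite set $\mathcal C$ of self-replicating homeomorphisms. If $\Gamma$ acts on a uniformly convex space and $T$ has a fixed point, then $\Gamma$ has a fixed point.
\end{corollary}

\begin{proof}
Let $p$ be fixed by $T$. The factors of a $\mathcal C$-product $\gamma$ commute, so we can group together the copies of each $w$. Each nonempty group is conjugate to $w_{I_0}$ by an element of $T$. Hence $|\gamma|_p\leq\sum_{w\in\mathcal C}|w_{I_0}|_p$, and Lemma \ref{lem:central} applies.
\end{proof}

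\subsection{Sparse powers in a Heisenberg group}\label{ss:heis}

In this paragraph $E$ is uniformly convex and $\kappa=1-\delta(1/4)/2$, so that $\kappa<1$. The following lemma is a form of Oppenheim's estimate \cite{Opp}.

\begin{lemma}\label{lem:contraction}
Let $\alpha,\beta,w$ be invertible linear isometries of $E$ such that $\alpha\beta=w\beta\alpha$ and $w$ commutes with $\alpha$ and $\beta$. Then, for all $\xi\in E$,
$$\Big\|\frac{1+\alpha}2\,\frac{1+\beta}2\,\xi\Big\|\leq\kappa\|\xi\|+\|\xi+w\xi\|.$$
\end{lemma}

\begin{proof}
We may assume that $\|\xi\|=1$. If two of the vectors $\xi,\alpha\xi,\beta\xi,\alpha\beta\xi$ are at distance at least $1/4$, their common average has norm at most $\kappa$. Otherwise $\|\alpha\beta\xi-\xi\|<1/4$ and $\|\beta\alpha\xi-\xi\|<1/2$. Then $\|w\xi-\xi\|=\|\alpha\beta\xi-\beta\alpha\xi\|<3/4$, so $\|\xi+w\xi\|>1$ and the inequality is trivial.
\end{proof}

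For $n\geq2$, put
$$D_n=\{0,1,\dots,n^2+n-1\}\cup\{\,ln^2-s\mid 1\leq l\leq n^2,\ 0\leq s<n\,\}.$$
Let $U_n$ be the set of sums of distinct powers $2^i$ with $i\in D_n$, including the empty sum. It has at most $2^{3n^3}$ elements. The point of the next proposition is that its conclusion concerns $2^{n^4-n^2}$ elements, and that its constant does not depend on $n$.

\begin{proposition}\label{prop:sparse}
The following holds for all $n$ larger than a constant depending only on $\kappa$. Let $x,y$ be invertible affine isometries of $E$ such that $z=[x,y]$ commutes with $x$ and $y$. Let $p\in E$ satisfy $|x^k|_p\leq1$ and $|y^k|_p\leq1$ for all $k\in U_n$. Then
$$\big|z^{2^{n^2}k}\big|_p\leq15\qquad\text{for }0\leq k\leq2^{n^4-n^2}.$$
\end{proposition}

\begin{proof}
Put $m=n^2$, $N=n^4$ and $L=2^m$. For $k,l\in U_n$ we have $z^{kl}=[x^k,y^l]$, so $|z^{kl}|_p\leq4$. In particular
\begin{equation}\label{eq:top}
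\big|z^{2^Nl}\big|_p\leq4\qquad(0\leq l\leq L).
\end{equation}
A probability measure on the group $\langle x,y\rangle$ with finite support acts on $E$ by averaging. This action is affine, and its linear part, denoted by $\pi(\cdot)$, has norm at most $1$. Consider the measures
$$X=\prod_{i\in D_n}\frac{1+x^{2^i}}2,\qquad Y=\prod_{i\in D_n}\frac{1+y^{2^i}}2,\qquad Z_d=\frac1{2^{N-d}L}\sum_{0\leq l<2^{N-d}L}z^{2^dl}$$
for $m\leq d\leq N$. The measures $X$ and $Y$ are supported on powers with exponents in $U_n$, so
\begin{equation}\label{eq:start}
\|XYZ_Np-p\|\leq6.
\end{equation}
A telescoping sum and \eqref{eq:top} give
\begin{equation}\label{eq:telescope}
\big\|z^{2^d}Z_dp-Z_dp\big\|=\frac{|z^{2^NL}|_p}{2^{N-d}L}\leq\frac4{2^{N-d}L}.
\end{equation}

Fix $d$ with $m\leq d<N$. We estimate the distance between $XYZ_dp$ and $XYZ_{d+1}p$. Write $d=i+j$, where $0\leq i<m$ and $j$ is a multiple of $m$. Then $i+s$ and $j-s$ belong to $D_n$ for $0\leq s<n$. In particular $g=z^{2^d}$ satisfies $|g|_p\leq4$. Put $w=\pi(g)$ and $q=Z_{d+1}p$. Since $Z_d=\frac{1+g}2Z_{d+1}$, the vector $\xi=Z_dp-Z_{d+1}p$ equals $(gq-q)/2$, and $\xi+w\xi=(g^2q-q)/2$. As $g$ commutes with $Z_{d+1}$, and by \eqref{eq:telescope}, we get
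\begin{equation}\label{eq:xi}
\|\xi\|\leq2,\qquad\|\xi+w\xi\|\leq2/L.
\end{equation}
Since $g$ is central, these bounds persist when we apply to $\xi$ the linear part of any probability measure.

Put $x_s=x^{2^{i+s}}$, $y_s=y^{2^{j-s}}$, $X_s=(1+x_s)/2$ and $Y_s=(1+y_s)/2$ for $0\leq s<n$. We can write
$$XY=X'\,(X_0\cdots X_{n-1})(Y_0\cdots Y_{n-1})\,Y'$$
for some probability measures $X'$ and $Y'$. Let $\xi'=\pi(Y')\xi$. We have $[x_s,y_s]=g$, so $n$ applications of Lemma \ref{lem:contraction} give
$$\big\|\pi(X_0Y_0X_1Y_1\cdots X_{n-1}Y_{n-1})\xi'\big\|\leq2\kappa^n+2n/L.$$
For $s'<s$ we have $[x_s,y_{s'}]=g^{2^{s-s'}}$. Hence, when the two products $X_0Y_0\cdots X_{n-1}Y_{n-1}$ and $X_0\cdots X_{n-1}Y_0\cdots Y_{n-1}$ are expanded, corresponding terms differ by a factor $g^r$ with $r$ even and $|r|\leq n2^n$. For such $r$,
$$\|w^r\xi'-\xi'\|\leq\frac{|r|}2\,\|w^2\xi'-\xi'\|\leq|r|\,\|\xi'+w\xi'\|\leq2n2^n/L.$$
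Therefore
$$\|XYZ_dp-XYZ_{d+1}p\|=\|\pi(XY)\xi\|\leq2\kappa^n+2n(1+2^n)2^{-n^2}.$$

For large $n$ the right-hand side is at most $1/N$. Summing over $d$ and using \eqref{eq:start}, we find that $p'=XYZ_mp$ is at distance at most $7$ from $p$. Since $z$ is central, \eqref{eq:telescope} gives $|z^{2^m}|_{p'}\leq4/(2^{N-m}L)$. So $|z^{2^mk}|_{p'}\leq4/L\leq1$ for $0\leq k\leq2^{N-m}$, and the proposition follows.
\end{proof}

\subsection{Storing many elements in one homeomorphism}\label{ss:storing}

Let $K$ be the interval of Proposition \ref{prop:heis}, and fix a standard interval $K'$ disjoint from $K$. Let $J_1$ be the image of $J_0$ by the increasing affine map $[0,1]\to K$, and let $J_2$ be its image by the increasing affine map $[0,1]\to J_1$. Put $\sigma=\tau_{J_1}\in T$. The intervals $\sigma^i(J_2)$, $i\geq0$, are pairwise disjoint and lie in $J_1$.

\begin{lemma}\label{lem:extract}
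Let $r\geq0$ and $\chi,f\in\Homeo_+([0,1])$. Suppose that $\chi$ coincides with $f_{\tau^r(J_0)}$ on $\tau^r(J_0)$, and that $g\in\Homeo_+(\Sone)$ coincides with $(\tau^r)_K$ on $K$. Then, for all $i$,
$$\big[\,g^{-1}\chi_K\chi_{K'}^{-1}g,\ \sigma^i\,\big]=[f_{J_1},\sigma^i].$$
\end{lemma}

\begin{proof}
The homeomorphisms $g^{-1}\chi_K\chi_{K'}^{-1}g$ and $f_{J_1}$ coincide on $J_1$, which contains the support of $\sigma$.
\end{proof}

\begin{lemma}\label{lem:decomp}
There is a constant $C_0$ such that every element of $T$ is a product of at most $C_0$ factors, each of which belongs to $S_T$ or has the form $[f_{J_1},\sigma^i]^{\pm1}$ with $f\in F$ and $i\in\{1,2\}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:frag} to $J_2$, and recall that every element of $F'$ is a product of two commutators. It remains to treat a commutator $[g,h]$, where $g,h\in T$ are supported in $J_2$. Since $J_2$, $\sigma(J_2)$ and $\sigma^2(J_2)$ are pairwise disjoint, $[g,h]=[[g,\sigma],[h,\sigma^2]]$. Both $g$ and $h$ have the form $f_{J_1}$ with $f\in F$.
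\end{proof}

\subsection{End of the proof}\label{ss:end}

By Proposition \ref{prop:G}, to prove Theorem \ref{thm:main} it remains to show that $G$ has property $\FUC$. Let $\mathcal W$ be the image by $W$ of a finite generating set of $\Z^3\times F$. Then $S=S_T\cup\{w_{I_0}\mid w\in\mathcal W\}$ generates $G$. Suppose that $G$ does not have property $\FUC$. By Lemma \ref{lem:scaling}, it acts on a uniformly convex space $E$ with $\inf_p|S|_p>0$. We take $x,y,z,e$ from Proposition \ref{prop:heis}, and we only consider large integers $n$.

\medskip
\emph{First step: enlarging the generating set.} Apply Lemma \ref{lem:frag}, with the interval $I_0$, to each $x^k$ with $k\in U_n$. Let $F_n\subset F$ be the set of the elements $f$ which occur, together with their inverses. It has at most $8\cdot2^{3n^3}$ elements. Let $B_n\subset T$ be the set of products of at most $\sqrt n$ elements of $S_T\cup\{f_{I_0}\mid f\in F_n\}$. It has at most $2^{4n^{7/2}}$ elements.

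Now apply Lemma \ref{lem:decomp} to each element of $B_n$, and list the elements of $F$ which occur as $f_0,\dots,f_R$. We have
$$R\leq C_0\,2^{4n^{7/2}}\leq2^{n^4-n^2}.$$
Put $r_k=64\cdot2^{n^2}k$ and
$$\chi_n=\prod_{k=0}^R(f_k)_{\tau^{r_k}(J_0)}\in F.$$
Finally, define a finite subset of $G$ by
$$S_n=S\cup\{f_{I_0}\mid f\in F_n\}\cup\{W(0,\chi_n)_{I_0}\}.$$
The number $\mu_n=\inf_p|S_n|_p$ is positive. Choose $p_n\in E$ with $|S_n|_{p_n}\leq2\mu_n$.

\medskip
\emph{Second step: the displacement of $B_n$.} We say that a family of elements depending on $n$ is \emph{controlled} if its members $g$ satisfy $|g|_{p_n}\leq C\mu_n$ with $C$ independent of $n$. The set $S_n$ is controlled, and so is any fixed finite subset of $G$. Products of a bounded number of controlled elements and their inverses are controlled.

By the choice of $F_n$, the powers $x^k$ with $k\in U_n$ are controlled. By Proposition \ref{prop:heis}, so are the powers $y^k$ with $k\in U_n$. Proposition \ref{prop:sparse}, applied after rescaling the norm, shows that the elements
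$$g_k=z^{2^{n^2}k}\qquad(0\leq k\leq R)$$
are controlled. The element $(\chi_n)_K(\chi_n)_{K'}^{-1}$ is controlled by the second point of Lemma \ref{lem:W}. Since $g_k$ coincides with $(\tau^{r_k})_K$ on $K$, Lemma \ref{lem:extract} shows that the commutators $[(f_k)_{J_1},\sigma^i]$, for $i\in\{1,2\}$, are controlled. By the choice of the $f_k$, the set $B_n$ is controlled.

\medskip
\emph{Third step: passing to the limit.} Let $E_\omega$ be the rescaled limit defined by $(p_n)$ and $(\mu_n)$. Let $\Gamma$ be the group of controlled sequences $(g_n)$ in $G$. It acts on $E_\omega$ and contains $T$ as a group of constant sequences. A sequence $(w_n)$ in $\Homeo_+([0,1])$ with $(w_n)_{I_0}\in S_n$ defines a cell of $\Gamma$, whose element of index $I$ is the sequence $((w_n)_I)_n$. Consider two sets of such cells.
\begin{itemize}
\item The finite set $\mathcal C_1$ is given by the constant sequences in $\mathcal W$ and by the sequence $(W(0,\chi_n))_n$.
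\item The set $\mathcal C_2$ is given by all the sequences whose $n$th term belongs to $F_n$.
\end{itemize}

Let $T^*\subset\Gamma$ be generated by $T$ and the elements of the cells in $\mathcal C_2$. The $n$th term of any given element of $T^*$ belongs to $B_n$ for all large $n$. By the second step, $T^*$ has a bounded orbit in $E_\omega$. So it fixes a point $p$.

Put $\mathcal C=\mathcal C_1\cup\mathcal C_2$ and let $\gamma$ be a $\mathcal C$-product. Its factors commute. Those coming from $\mathcal C_2$ have their product in $T^*$. If a given $w\in\mathcal C_1$ occurs in $\gamma$, the product of its copies is conjugate to $w_{I_0}$ by an element of $T$. Here we use that the conjugating elements in Lemma \ref{lem:W} do not depend on $(v,f)$, hence not on $n$. It follows that
$$|\gamma|_p\leq\sum_{w\in\mathcal C_1}|w_{I_0}|_p.$$
By Lemma \ref{lem:central}, some point $q=(q_n)$ of $E_\omega$ is fixed by $T$ and by all the cells in $\mathcal C$.

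By definition of $\mu_n$, there is $s_n\in S_n$ with $|s_n|_{q_n}\geq\mu_n$. The sequence $(s_n)$ moves $q$ by at least $1$. But on a set of indices belonging to $\omega$, it agrees with an element of $S_T$ or with $w_{I_0}$ for some $w\in\mathcal C$, so it fixes $q$. This contradiction proves Theorem \ref{thm:main}. \qed

\section{Countable groups are contained in groups with the fixed point property}\label{s:embedding}

\subsection{The circle}

\begin{proof}[Proof of Theorem \ref{thm:embedding}]
Let $H\subset\Homeo_+(\Sone)$ be countable. Each element of $H$ is a finite product of homeomorphisms supported in proper closed arcs. By (T3), each of these is conjugate by an element of $T$ to a homeomorphism supported in $J_2$. So $H$ is contained in the group generated by $T$ and a sequence $(g_k)_{k\geq0}$ of homeomorphisms supported in $J_2$.

The infinite product $\prod_{i\geq0}\sigma^ig_k\sigma^{-i}$ has factors with disjoint supports in $J_1$. It equals $(f_k)_{J_1}$ for some $f_k\in\Homeo_+([0,1])$, and $g_k=[(f_k)_{J_1},\sigma]$. Put
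$$\chi=\prod_{k\geq0}(f_k)_{\tau^k(J_0)},\qquad\Gamma=\big\langle G,\ W(0,\chi)_{I_0}\big\rangle.$$
By Lemma \ref{lem:W}, $\Gamma$ contains $\chi_K\chi_{K'}^{-1}$. By Lemma \ref{lem:extract} with $g=(\tau^k)_K$, it contains every $g_k$, hence $H$. The group $\Gamma$ is generated by $T$ and copies of finitely many self-replicating homeomorphisms, so it is simple by Lemma \ref{lem:simple}. In any action of $\Gamma$ on a uniformly convex space, $G$ has a fixed point by Theorem \ref{thm:main}. By Corollary \ref{cor:central}, so does $\Gamma$.

Now let $H\subset\Homeo(\Sone)$ be countable, and let $\iota$ be the reflection $x\mapsto-x$. Construct $\Gamma$ as above for the orientation-preserving subgroup of $\langle H,\iota\rangle$. The reflection normalizes $T$, and the mirror image of a self-replicating homeomorphism is self-replicating. So the same argument shows that $\langle\Gamma,\iota\Gamma\iota\rangle$ has property $\FUC$. This group has index two in $\langle\Gamma,\iota\rangle$, which contains $H$.
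\end{proof}

\subsection{The line}

The next lemma adapts Serre's theorem on central extensions of Kazhdan groups \cite[Theorem 1.7.11]{BHV}.

\begin{lemma}\label{lem:lift}
Let $\Gamma\subset\Homeo_+(\Sone)$ be a finitely generated simple group which contains $T$ and has property $\FUC$. Then the group $\widetilde\Gamma$ of all lifts to $\R$ of elements of $\Gamma$ has property $\FUC$.
\end{lemma}

\begin{proof}
Let $c$ be the translation by $1$, which is central in $\widetilde\Gamma$. The commutator subgroup of $\widetilde\Gamma$ is torsion-free and maps onto $\Gamma$, which has torsion. So it meets $\langle c\rangle$ nontrivially, and $\widetilde\Gamma$ has finite abelianization.

Let $\widetilde\Gamma$ act on a uniformly convex space $E$ by $g\xi=\pi(g)\xi+\beta(g)$. By the mean ergodic theorem, the averages $\frac1N\sum_{0\leq k<N}\pi(c)^k$ converge strongly to a projection $Q$ onto the space $E^c$ of vectors fixed by $\pi(c)$. It commutes with $\pi(\widetilde\Gamma)$. The cocycle $Q\beta$ defines an action on $E^c$, in which $c$ is the translation by $v=Q\beta(c)$. As $c$ is central, $v$ is fixed by $\pi(\widetilde\Gamma)$. So $\Gamma$ acts on the uniformly convex space $E^c/\R v$, and has a fixed point there. Hence $\widetilde\Gamma$ preserves an affine subspace $\xi+\R v$ of $E^c$ and acts on it by translations. These are trivial, since the abelianization is finite. Thus $\pi(g)\xi+Q\beta(g)=\xi$ for all $g$.

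Returning to the action on $E$, put $\xi_N=\frac1N\sum_{0\leq k<N}c^k\xi$. Then $g\xi_N-\xi_N$ tends to $Q(g\xi-\xi)=0$ for every $g$. As the action was arbitrary, Lemma \ref{lem:scaling} gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:line}]
A countable group is left-orderable if and only if it embeds in $\Homeo_+(\R)$. The group $\widetilde G$ is an extension of $G$ by $\Z$, so it is finitely presented, and it has property $\FUC$ by Lemma \ref{lem:lift}.

A countable left-orderable group $H$ acts faithfully on the circle, preserving the orientation and fixing $0$. Let $\Gamma\supset H$ be the simple group constructed in the proof of Theorem \ref{thm:embedding}. The lifts which fix $0$ embed $H$ in $\widetilde\Gamma$, and Lemma \ref{lem:lift} applies.
\end{proof}

\subsection{Generalized interval exchange transformations}

We use two results of Cornulier \cite[Sections 1 and 2]{Cor} about a group $H$ of piecewise continuous transformations of the circle. First, if $H$ has property (T), the number of discontinuities is bounded on $H$. Second, if this number is bounded on $H$, then $H$ acts by homeomorphisms on a Hausdorff one-dimensional manifold $M$, and the two actions are intertwined by a homeomorphism between complements of finite subsets of the circle and of $M$. These results apply to $\GIET$, since identifying $0$ with $1$ changes the number of discontinuities by a bounded amount.

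\begin{proof}[Proof of Theorem \ref{thm:giet}]
The implication $1.\Rightarrow2.$ is clear, and $2.\Rightarrow3.$ is the first result above.

For $3.\Rightarrow4.$, take $M$ from the second result. It has finitely many components, each a circle or an open interval. Adding one point to each interval turns $M$ into some $\Sone_n$, and the action of $H$ extends by homeomorphisms.

For $4.\Rightarrow1.$, we may view $H$ as a subgroup of $\Homeo(\Sone_n)=\Homeo(\Sone)^n\rtimes\mathfrak S_n$. The coordinates of the elements of $H$ generate a countable subgroup of $\Homeo(\Sone)$. By Theorem \ref{thm:embedding}, it is contained in a finitely generated group $\Gamma\subset\Homeo(\Sone)$ with property $\FUC$. Then $\Gamma^n\rtimes\mathfrak S_n$ contains $H$, is finitely generated, and has property $\FUC$.
\end{proof}

\end{document}
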